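# A polyhedral rule for the Belkale–Kumar product

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a positive rule for all structure constants of the Belkale–Kumar product on $H^*(G/P)$, uniformly in the Lie type and the parabolic subgroup. Each nonzero constant is the number of lattice points in a fiber of a piecewise-linear map, multiplied by an explicit factor which is $1$ in simply-laced types. The rule comes from writing a Levi-movable Schubert problem as a rational self-map of a torus which preserves the volume form up to this factor. We also exhibit explicit flags at which all these problems are transverse, and deduce unconditionally that the constants of the classical groups are in $\#\mathrm P$.

**Contents**

1. Introduction
2. Schubert cells and the Belkale–Kumar product
3. Torus charts and volume forms
4. Volume-preserving maps from Schubert problems
5. Tropicalizations of volume-preserving maps
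6. Transversality and the polyhedral rule
7. Counting complexity in types $A$, $B$, $C$, $D$

## 1. Introduction

The central problem of Schubert calculus is to describe the structure constants of the cohomology ring of a flag variety as cardinalities of explicit sets. Kiritchenko–Smirnov–Timorin [KST] proposed to look for such sets in polyhedral geometry, and Fujita [Fuj] extended their model to type $C$ by means of string parametrizations of Demazure crystals. These works write a product of two Schubert classes as a sum of faces of a polytope, but they do not expand this sum in the Schubert basis. Here we give a lattice-point rule, in every Lie type, for all structure constants of the Belkale–Kumar product.

Fix a simply-connected complex simple group $G$, a Borel subgroup $B$, and a parabolic subgroup $P\supseteq B$. Let $W$ be the Weyl group, $w_0$ its longest element, $N:=\ell(w_0)$, and $W^P$ the set of minimal coset representatives. Write $X_w,X^w\subseteq G/B$ for the Schubert variety and the opposite Schubert variety, and set $[X^u]\cdot[X^v]=\sum_w c_{u,v}^w[X^w]$. The constants with $u,v,w\in W^P$ are those of $H^*(G/P;\mathbb Z)$.

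Let $\Phi(w)$ be the set of positive roots made negative by $w$, and $\chi_w$ their sum. A triple $u,v,w\in W^P$ is *Levi-movable* if $c_{u,v}^w\neq0$ and $\chi_w-\chi_u-\chi_v$ lies in the span of the roots of the Levi subgroup of $P$. Belkale–Kumar [BK] proved that keeping only these constants defines an associative product $\odot$. This product governs the irredundant inequalities of the tensor cone of $G$ [BK, Res1], and it is the cup product when $G/P$ is cominuscule.

Let $Z$ be the variety of pairs consisting of a triple of flags, two of which are normalized, and a solution of the Schubert problem defining $c_{u,v}^w$. Forgetting the solution gives a map $\phi$ of degree $c_{u,v}^w$. On its target we use the coordinates
$$y_{\mathbf i}(t):=\exp(t_1f_{i_1})\cdots\exp(t_Nf_{i_N})$$
attached to a reduced word $\mathbf i$ for $w_0$, which also underlie the string parametrization (see [Kav]). Forgetting instead each of the three flags in turn gives a map $\psi$ from $Z$ to a product of three open Richardson varieties. Their Deodhar tori supply $N$ coordinates $p_1,\dots,p_N$, which are generalized minors. Precise definitions are in Sects. 3 and 4.

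Put $d_\alpha:=2/(\alpha,\alpha)$, with long roots of squared length $2$, and
$$\kappa:=\frac{\prod_{\alpha\in\Phi(w)}d_\alpha}{\prod_{\alpha\in\Phi(u)}d_\alpha\,\prod_{\alpha\in\Phi(v)}d_\alpha}.$$
We abbreviate $\bigwedge_k dt_k/t_k$ to $d\log t$.

**Theorem 1** (see Corollary 4.4). *For a Levi-movable triple, $\psi$ is birational. The rational map $\Gamma:=\phi\circ\psi^{-1}$, $p\mapsto t$, has degree $c_{u,v}^w$ and satisfies $\Gamma^*(d\log t)=\pm\kappa\, d\log p$.*

Let $\Theta\colon\mathbb R^N\to\mathbb R^N$ be the tropicalization of $\Gamma$. Each of its coordinates is a difference of support functions of two Newton polytopes.

**Theorem 2** (see Theorem 6.5). *For a Levi-movable triple, $\kappa$ is a positive integer, and*
$$c_{u,v}^w=\kappa\cdot\#\{\mathbf a\in\mathbb Z^N\mid \Theta(\mathbf a)=\kappa\cdot(1,2,\dots,N)\}.$$
*The vector $(1,2,\dots,N)$ may be replaced by any strictly increasing sequence of positive integers.*

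The closest earlier results are the following. Thomas–Yong [TY] gave a uniform rule for cominuscule $G/P$, in which the same factor $\kappa$ appears, and Chaput–Perrin [CP] extended it to $\Lambda$-minuscule classes. Knutson–Purbhoo [KP] gave a puzzle rule for $\odot$ in type $A$. Francone–Ressayre [FR] proved that the nonzero constants of $\odot$ equal $1$ when $P=B$. Ressayre [Res2] and Richmond [Ric] reduced the general case to maximal $P$. We know of no earlier positive rule for $\odot$ on the symplectic and orthogonal Grassmannians of $k$-planes for general $k$, and of none which is uniform in $(G,P)$.

Theorem 1 yields a tropical count over a generic point. To reach the specific point in Theorem 2, we prove an explicit form of Kleiman's transversality theorem. Set $q_1:=t_1$, $q_k:=t_k/t_{k-1}$ for $k\geq2$, and
$$\mathcal D:=\{t\mid 0<|q_k|<2^{-81N^3}\text{ for all }k\}.$$

**Theorem 3** (see Theorems 6.4 and 6.5). *For a Levi-movable triple and every $t\in\mathcal D$, the intersection $X_w\cap X^u\cap y_{\mathbf i}(t)X_{w_0v}$ is transverse. If $\kappa=1$, then its points are naturally labeled by the lattice points in Theorem 2, and they are all real when $t$ is real.*

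Schubert problems with only real solutions were constructed by Vakil [Vak] and Mukhin–Tarasov–Varchenko [MTV] on Grassmannians, and by Purbhoo [Pur] on maximal orthogonal Grassmannians. Theorem 3 provides such instances for all Levi-movable triples of simply-laced type.

Membership in $\#\mathrm P$ is the usual formal meaning of a positive rule (see [PR], and [San] for conditional results on Schubert structure constants). Theorem 3 gives it for $\odot$ without any hypothesis.

**Corollary 4** (see Theorem 7.1). *The structure constants of the Belkale–Kumar product in types $A$, $B$, $C$, $D$ are in $\#\mathrm P$.*

We do not obtain a rule for triples which are not Levi-movable, and the general problem remains open. Our volume identity (Theorem 4.3) holds for them too, but our proofs of birationality and transversality use Levi-movability.

## 2. Schubert cells and the Belkale–Kumar product

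This section fixes notation and recalls the tangent space analysis of [BK].

Write $B=HU$, let $U^-$ be the opposite unipotent subgroup, and let $\mathfrak g\supseteq\mathfrak b\supseteq\mathfrak n$ be the Lie algebras of $G,B,U$. Denote by $\Phi^+$, $\alpha_i$, $\varpi_i$ the positive roots, the simple roots and the fundamental weights, and put $\rho:=\sum_i\varpi_i$. Fix a Chevalley basis with root vectors $e_\alpha,f_\alpha$ for $\alpha\in\Phi^+$. The invariant form satisfies $(e_\alpha,f_\alpha)=d_\alpha$. All varieties and maps constructed in Sects. 2–4 are defined over $\mathbb Q$.

Set $x_i(z):=\exp(ze_i)$ and $y_i(z):=\exp(zf_i)$. Let $\bar s_i$ be the image of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ in the $i$-th copy of $SL_2$, and define $\bar\tau$ for $\tau\in W$ by a reduced word. Computation in $SL_2$ gives
$$y_i(z)=x_i(z^{-1})\,\bar s_i\,\alpha_i^\vee(z)\,x_i(z^{-1}),\qquad \bar s_i\,x_i(z)\,\bar s_i=x_i(-z^{-1})\,\bar s_i\,\alpha_i^\vee(z)\,x_i(-z^{-1}).\tag{2.1}$$

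Let $v_\lambda$ be a highest weight vector of the irreducible module $V(\lambda)$. We write $\Delta_{\tau\lambda}(g)$ for the coefficient of $\bar\tau v_\lambda$ in the weight decomposition of $gv_\lambda$, and put $\Delta:=\Delta_{w_0\rho}$. Then $\Delta$ equals $h^\rho$ on $U\bar w_0hU$ for $h\in H$, and vanishes outside $Bw_0B$.

Points of $G/B$ are called *flags*. For $E=gB$, put $\mathfrak b_E:=\mathrm{Ad}(g)\mathfrak b$, $\mathfrak n_E:=\mathrm{Ad}(g)\mathfrak n$, and $C_\tau(E):=gU\bar\tau B/B$. Let $X_\tau(E)$ be the closure of $C_\tau(E)$. We omit $E$ when $E=B$. The conditions $F\in C_\tau(E)$ and $E\in C_{\tau^{-1}}(F)$ are equivalent, and for $\tau=w_0$ they say that $E$ and $F$ are *opposite*.

Fix $u,v,w\in W^P$ with $\ell(u)+\ell(v)=\ell(w)$, and set
$$c:=c_{u,v}^w,\qquad (w_1,w_2,w_3):=(w,\ w_0u,\ w_0v).$$
Thus $\sum_a\ell(w_a)=2N$. By Kleiman's theorem [Kle], for general flags $E_1,E_2,E_3$ the intersection $\bigcap_aX_{w_a}(E_a)$ consists of $c$ points. They lie in the open cells $C_{w_a}(E_a)$, which meet transversally there.

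The *level* $\mathrm{lev}(\alpha)$ of an element of the root lattice is the sum of its coefficients at the simple roots outside the Levi subgroup of $P$. For $j\geq0$, let $\mathfrak n^j\subseteq\mathfrak n$ be spanned by the $e_\alpha$ of level at least $j$. These subspaces are $B$-stable, and $[\mathfrak n^i,\mathfrak n^j]\subseteq\mathfrak n^{i+j}$. Hence they define a filtration $\mathfrak n_F^j$ of $\mathfrak n_F$ for each flag $F$. Given flags $F,E_1,E_2,E_3$, put
$$\mathfrak m_a:=\mathfrak n_F\cap\mathfrak n_{E_a},\qquad \mathfrak m_a^j:=\mathfrak n_F^j\cap\mathfrak n_{E_a}.$$
Addition defines linear maps
$$\sigma\colon\bigoplus_a\mathfrak m_a\to\mathfrak n_F,\qquad \sigma_j\colon\bigoplus_a\mathfrak m_a^j/\mathfrak m_a^{j+1}\to\mathfrak n_F^j/\mathfrak n_F^{j+1}.$$

If $F=B$ and $E_a=n_aw_a^{-1}B$ with $n_a\in U$, then $\mathfrak m_a$ has the basis $\mathrm{Ad}(n_a)e_\alpha$, $\alpha\in\Phi_a$, where
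$$\Phi_1:=\Phi^+\setminus\Phi(w),\qquad\Phi_2:=\Phi(u),\qquad\Phi_3:=\Phi(v).$$
Since $u,v,w\in W^P$, every positive root of level $0$ lies in $\Phi_1$, and none lies in $\Phi_2$ or $\Phi_3$. Let $m_a^j$ be the number of roots in $\Phi_a$ of level at least $j$. By semicontinuity,
$$\dim\mathfrak m_a^j\geq m_a^j\quad\text{for }F\in X_{w_a}(E_a),\tag{2.2}$$
with equality on the open cell. For $j=0$, equality holds only there.

The tangent space of $C_{w_a}(E_a)$ at $F$ is $(\mathfrak b_F+\mathfrak b_{E_a})/\mathfrak b_F$, whose annihilator is $\mathfrak m_a$. So the three cells are transverse at a common point $F$ if and only if $\sigma$ is bijective.

**Lemma 2.1** (cf. [BK]). *If the triple is Levi-movable, then $\sum_am_a^j=\dim\mathfrak n^j$ for all $j\geq0$. At a point of transverse intersection of the three cells, all $\sigma_j$ are bijective.*

*Proof.* Such a point exists since $c\neq0$. At this point $\sigma$ embeds $\bigoplus_a\mathfrak m_a^j$ into $\mathfrak n_F^j$, so that $\dim\mathfrak n^j-\sum_am_a^j\geq0$. This difference is zero for $j=0$. Its sum over $j\geq1$ is $\mathrm{lev}(\chi_w-\chi_u-\chi_v)=0$. Hence all these embeddings are bijective, and so are the maps $\sigma_j$. ∎

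## 3. Torus charts and volume forms

We now describe the coordinates $p$ and $t$. The charts are those of Deodhar [Deo] and Marsh–Rietsch [MR], and of Lusztig and Berenstein–Zelevinsky [BZ]. Their logarithmic volume forms were studied by Rietsch [Rie]. We include proofs because we need the exact normalizations.

Volume forms are considered up to sign. The Chevalley basis gives a volume element on each subquotient of $\mathfrak g$ spanned by a part of it. This normalizes the invariant forms on $G$, $G/U$, $U^-$, and the $H$-stable subgroups of $U$, as well as a $U$-invariant form $\mu_\tau$ on $C_\tau$. When one of these groups acts freely and preserves a volume form, we divide by its Haar form to obtain a form on the quotient.

A lift $\tilde E=gU$ of a flag $E=gB$ transports the volume element of $\mathfrak g/\mathfrak b$ to a volume form $\omega(\tilde E)$ on $T_E(G/B)$. Put $D(gU,g'U):=\Delta(g^{-1}g')$. This function is symmetric up to sign and is nonzero exactly on opposite pairs. For $h\in H$, we have
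$$\omega(\tilde Eh)=h^{2\rho}\omega(\tilde E),\qquad D(\tilde Eh,\tilde E')=h^\rho D(\tilde E,\tilde E').\tag{3.1}$$
A flag $E\in C_\tau$ has a *standard lift*, namely its unique lift to $U\bar\tau U/U$.

For a word $\mathbf j=(j_1,\dots,j_\ell)$, set
$$\beta_{\mathbf j}(z):=x_{j_1}(z_1)\bar s_{j_1}\cdots x_{j_\ell}(z_\ell)\bar s_{j_\ell},$$
and write $\beta_{\leq k}$ for the product of the first $k$ pairs of factors. If $\mathbf j$ is a reduced word for $\tau$, then $\beta_{\mathbf j}$ is an isomorphism from $\mathbb C^\ell$ onto $U\bar\tau\cap\bar\tau U^-$. It gives coordinates on $C_\tau$ in which $\mu_\tau=\pm dz$, since both forms are nowhere zero and they agree at the origin. We use repeatedly that, for $h\in H$ and $n\in U$,
$$hn\,x_j(z)\bar s_j\in x_j\big(h^{\alpha_j}(z+z')\big)\,\bar s_j\,s_j(h)\,U,\tag{3.2}$$
where $z'$ depends only on $n$ and $j$.

For $\tau,\tau'\in W$, the group $U$ acts freely on the variety of opposite pairs $(E,E')\in C_\tau\times C_{\tau'}$. Let $R(\tau,\tau')$ be the quotient, assumed to be nonempty. There is a unique element of $G$ carrying $(\tilde E,E')$ to $(U,w_0B)$, where $\tilde E$ is the standard lift. Applying it to the flag $B$ identifies $R(\tau,\tau')$ with the open Richardson variety $C_{\tau^{-1}}\cap C_{\tau'^{-1}}(w_0B)$. Let $\Omega(\tau,\tau')$ be the form on $R(\tau,\tau')$ induced by $\mu_\tau\wedge\mu_{\tau'}/D$, with $D$ evaluated on the standard lifts.

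Let $\mathbf j=(j_1,\dots,j_\ell)$ be a reduced word for $\tau^{-1}$ followed by one for $\tau'$. The map $z\mapsto(\beta_{\leq\ell(\tau)}B,\ \beta_{\mathbf j}(z)B)$ identifies $\mathbb C^\ell$ with the $U$-variety of pairs $(F,E')$ such that $F\in C_{\tau^{-1}}$ and $E'\in C_{\tau'}(F)$. Both this variety and $C_\tau\times C_{\tau'}$ are homogeneous $U$-bundles with fiber $C_{\tau'}$. Their structure groups are conjugate under $\overline{\tau^{-1}}$, which preserves the Haar forms. Hence $R(\tau,\tau')$ is also the quotient of $\{z\mid\Delta(\beta_{\mathbf j}(z))\neq0\}$ by $U$, and $\Omega(\tau,\tau')$ is induced by $dz/\Delta(\beta_{\mathbf j}(z))$.

Put $\pi_0:=e$, and let $\pi_k$ be the longer of $\pi_{k-1}$ and $\pi_{k-1}s_{j_k}$. Then $\pi_\ell=w_0$. Call $k$ *free* if $\pi_k=\pi_{k-1}$. There are $\ell-N$ free indices, and for each of them we have a $U$-invariant function
$$p_k:=\Delta_{\pi_k\varpi_{j_k}}(\beta_{\leq k}).$$

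**Proposition 3.1.** *The functions $p_k$ define a birational map $R(\tau,\tau')\dashrightarrow(\mathbb C^\times)^{\ell-N}$, and $\Omega(\tau,\tau')=\pm d\log p$.*

*Proof.* For general $z$, write $\beta_{\leq k}\in U\bar\pi_kh_kU$ with $h_k\in H$. We show the following by induction on $k$: the flag $\beta_{\leq k}B\in C_{\pi_k}$ and the $p_i$ for free $i\leq k$ are birational coordinates on $\mathbb C^k$, the element $h_k$ is a Laurent monomial in these $p_i$, and
$$dz_1\wedge\dots\wedge dz_k=\pm h_k^\rho\ \mu_{\pi_k}\wedge\bigwedge_{i\leq k\text{ free}}d\log p_i.\tag{3.3}$$

Put $j:=j_k$ and $h:=h_{k-1}$. Choose a reduced word $\mathbf r$ for $\pi_{k-1}$, ending in $j$ if $k$ is free, and write $\beta_{\leq k-1}\in\beta_{\mathbf r}(\xi)hU$. By (3.2),
$$\beta_{\leq k}\in\beta_{\mathbf r}(\xi)\,x_j(\zeta)\bar s_j\,s_j(h)U,\qquad\zeta=h^{\alpha_j}(z_k+z'),$$
where $z'$ depends only on $z_1,\dots,z_{k-1}$. Replacing $z_k$ by $\zeta$ changes the factor $h^\rho$ to $h^{\rho-\alpha_j}=s_j(h)^\rho$.

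If $k$ is not free, then $(\xi,\zeta)$ are coordinates on $C_{\pi_k}$ and $h_k=s_j(h)$, as required. If $k$ is free, we apply the second identity of (2.1). The last entry of $\xi$ is translated by $-\zeta^{-1}$, and $h_k=\alpha_j^\vee(\zeta)s_j(h)$. So $p_k=h_k^{\varpi_j}$ is $\zeta$ times a monomial in the earlier $p_i$, and $s_j(h)^\rho d\zeta=h_k^\rho\,d\log\zeta$. This completes the induction.

Finally, $h_\ell^\rho=\Delta(\beta_{\mathbf j}(z))$, and $U$ acts simply transitively on $C_{w_0}$. Thus (3.3) for $k=\ell$ gives the assertion. ∎

From now on, fix a reduced word $\mathbf i$ for $w_0$, and let $\pi_k$ denote $s_{i_1}\cdots s_{i_k}$. For $n\in U$, put $A_{k,i}(n):=\Delta_{\varpi_i}(n\bar\pi_k)$.

**Proposition 3.2.** *Let $t\in(\mathbb C^\times)^N$ and $g=y_{\mathbf i}(t)$. Define $h_0:=1$ and $h_k:=s_{i_k}(h_{k-1})\,\alpha_{i_k}^\vee(t_k)$.*

1. *We have $y_{i_1}(t_1)\cdots y_{i_k}(t_k)\in U\bar\pi_kh_kU$. In particular, $gB=nw_0B$ for a unique $n\in U$.*
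2. *We have $A_{k,i}(n)=h_k^{-\varpi_i}$. Each $t_k$ is a product of at most five factors of the form $A_{l,i}(n)^{\pm1}$.*
3. *We have $dg/\Delta(g)=\pm d\log t$, and $y_{\mathbf i}\colon(\mathbb C^\times)^N\to U^-$ is an open embedding.*

*Proof.* By (3.2) and the first identity of (2.1), the partial product lies in $\beta_{\leq k}(\xi)h_kU$, formed with the word $\mathbf i$, where $\xi_k=h_{k-1}^{\alpha_{i_k}}(t_k^{-1}+z')$ and $z'$ depends only on $t_1,\dots,t_{k-1}$. This proves (1).

We have $n\bar w_0=\beta_{\mathbf i}(\xi)$, so $n\bar\pi_k\in\beta_{\leq k}(\xi)U$. Since $\Delta_{\varpi_i}=1$ on $U^-$, we obtain $A_{k,i}(n)h_k^{\varpi_i}=1$. For $i=i_k$, we have $t_k=h_k^{\varpi_i}h_{k-1}^{-s_i\varpi_i}$, and $s_i\varpi_i+\varpi_i$ is a sum of at most three fundamental weights. This proves (2).

The formula for $\xi_k$ gives $d\xi_1\wedge\dots\wedge d\xi_k=\pm h_k^{-\rho}\bigwedge_{l\leq k}d\log t_l$ by induction. By (3.1), $dg=\pm h_N^{2\rho}\mu_{w_0}$, while $\Delta(g)=h_N^\rho$. This gives the formula in (3). So $y_{\mathbf i}$ is étale, and it is injective by (2). ∎

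## 4. Volume-preserving maps from Schubert problems

In this section we prove Theorem 1. We assume that $c\neq0$, and read the index $a$ modulo $3$.

Let $\tilde Z\subseteq\prod_aC_{w_a^{-1}}$ be the nonempty open set of pairwise opposite triples $(E_1,E_2,E_3)$. These are instances of the Schubert problem having $F=B$ as a solution. Put $Z:=U\backslash\tilde Z$, which is irreducible of dimension $N$.

Translate by the unique element of $G$ carrying $(\tilde E_1,E_2)$ to $(U,w_0B)$, where $\tilde E_1$ is the standard lift. This identifies $Z$ with
$$\{(F,g)\mid g\in U^-\cap Bw_0B,\ \ F\in C_{w_1}(B)\cap C_{w_2}(w_0B)\cap C_{w_3}(gB)\}.$$
The map $\phi(F,g):=g$ has degree $c$ by Kleiman's theorem. Remembering only the $U$-orbits of the three pairs $(E_a,E_{a+1})$ gives a second map
$$\psi\colon Z\to R:=\prod_{a=1}^3R(w_a^{-1},w_{a+1}^{-1}).$$
We have $\dim R=4N-3N=N$. Let $p_1,\dots,p_N$ be the coordinates on $R$ obtained by listing those of Proposition 3.1 for the three factors.

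**Proposition 4.1.** *If the triple is Levi-movable, then $\psi$ is birational.*

*Proof.* It suffices to show that $\psi$ is injective on the dense open set where $\sigma$ is bijective. Let $(E_a)$ and $(E_a')$ represent two points of this set with the same image. Choose $\gamma_a\in U$ carrying $(E_a,E_{a+1})$ to $(E_a',E_{a+1}')$. Then $g_a:=\gamma_{a-1}^{-1}\gamma_a$ fixes $E_a$, so that
$$g_a\in\exp\mathfrak m_a,\qquad g_1g_2g_3=1.\tag{4.1}$$
The elements $g_2,g_3$ lie in $\exp\mathfrak n^1$, and hence so does $g_1$. Suppose that all three lie in $\exp\mathfrak n^j$ for some $j\geq1$. By (4.1), their logarithms give an element of $\ker\sigma_j$. By Lemma 2.1, all three then lie in $\exp\mathfrak n^{j+1}$. Thus $g_a=1$ for all $a$. So the $\gamma_a$ coincide, and the two triples are in one $U$-orbit. ∎

**Remark 4.2.** The inverse of $\psi$ is computed by linear algebra. Represent a general point of $R$ by pairs $(E_1,E_2)$, $(E_2,E_3)$, $(E_3,nE_1)$. We can take $n\in\exp\mathfrak n^1$, since $\mathfrak m_1+\mathfrak n^1=\mathfrak n$. Solve $g_1g_2g_3n=1$ with $g_a\in\exp\mathfrak m_a^1$ level by level, inverting $\sigma_j$ at level $j$. The required triple is $(E_1,E_2,g_2E_3)$.

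The next theorem says that $\phi$ and $\psi$ have the same Jacobian up to a constant. It does not require Levi-movability.

**Theorem 4.3.** *We have $\phi^*(d\log t)=\pm\kappa\,\psi^*(d\log p)$.*

*Proof.* Put $\mathbf D:=\prod_aD(\tilde E_a,\tilde E_{a+1})$. Using the standard lifts, let $\Omega_Z$ be the form on $Z$ induced by $\mathbf D^{-1}\bigwedge_a\mu_{w_a^{-1}}$. Fix a point of $\tilde Z$, and write $E_a=n_aw_a^{-1}B$ with $n_a\in U$. All subquotients of $\mathfrak g$ attached to the pair $(B,E_a)$ are given the Chevalley volume elements transported by $\mathrm{Ad}(n_a)$. We compare both sides with $\Omega_Z$.

*The map $\psi$.* The tangent spaces are
$$TZ=\Big(\bigoplus_a\mathfrak n/\mathfrak m_a\Big)\Big/\mathfrak n,\qquad TR=\bigoplus_a\mathfrak n/(\mathfrak m_a\oplus\mathfrak m_{a+1}),$$
and $d\psi$ is induced by $(\xi_a)\mapsto(\xi_a-\xi_{a+1})$. Let $M$ be the quotient of $\mathfrak n^{\oplus3}$ by $\{(\xi_a-\xi_{a+1})_a\mid\xi_a\in\mathfrak m_a\}$. There are two exact sequences, both compatible with the volume elements:
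$$0\to TZ\to M\to\mathfrak n\to0,\qquad 0\to\bigoplus_a\mathfrak m_a\to M\to TR\to0.$$
Here $M\to\mathfrak n$ is the sum, and $\mathfrak m_a$ is included in the $a$-th summand. The composite $TZ\to TR$ is $d\psi$, and the composite $\bigoplus_a\mathfrak m_a\to\mathfrak n$ is $\sigma$. Each has, up to sign, the same determinant as $TZ\oplus\bigoplus_a\mathfrak m_a\to M$. By Proposition 3.1, we obtain
$$\psi^*(d\log p)=\pm(\det\sigma)\,\Omega_Z.\tag{4.2}$$

*The map $\phi$.* This map is the quotient by $G$ of
$$\hat\phi\colon G\times^U\tilde Z\to G/U\times G/B\times G/B,\qquad(\gamma,(E_a))\mapsto(\gamma\tilde E_1,\gamma E_2,\gamma E_3).$$
Let $\omega_{G/U}$ be the invariant form on $G/U$. On the source, the $G$-invariant form $\mathbf D^{-1}\omega_{G/U}\wedge\bigwedge_a\mu_{w_a^{-1}}$ induces $\Omega_Z$. On the target, consider
$$\mathbf D^{-1}\,\omega_{G/U}\wedge\omega(\tilde E_2)\wedge\omega(\tilde E_3).$$
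By (3.1), it does not depend on the lifts $\tilde E_2,\tilde E_3$. Evaluating at $(U,\bar w_0U,gU)$ shows that it induces $\pm dg/\Delta(g)$, which is $\pm d\log t$ by Proposition 3.2.

At $\gamma=1$, the differential of $\hat\phi$ carries $\bigoplus_a\mathfrak n/\mathfrak m_a$ identically onto the tangent spaces of the $U$-orbits. On the quotients, it induces
$$\mathfrak g/\mathfrak n\to\mathfrak g/(\mathfrak n+\mathfrak n_{E_1})\oplus\mathfrak g/(\mathfrak b+\mathfrak b_{E_2})\oplus\mathfrak g/(\mathfrak b+\mathfrak b_{E_3}).$$
This map carries $\mathfrak b/\mathfrak n$ onto $(\mathfrak b+\mathfrak b_{E_1})/(\mathfrak n+\mathfrak n_{E_1})$ with determinant $\pm1$. What remains is the natural map
$$\sigma^*\colon\mathfrak g/\mathfrak b\to\bigoplus_a\mathfrak g/(\mathfrak b+\mathfrak b_{E_a}).$$
Therefore
$$\phi^*(d\log t)=\pm(\det\sigma^*)\,\Omega_Z.\tag{4.3}$$

The maps $\sigma$ and $\sigma^*$ are transposes under the invariant form. Since $(e_\alpha,f_\alpha)=d_\alpha$, we have
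$$\det\sigma\cdot\prod_{\alpha\in\Phi^+}d_\alpha=\pm\det\sigma^*\cdot\prod_a\prod_{\alpha\in\Phi_a}d_\alpha.$$
That is, $\det\sigma^*=\pm\kappa\det\sigma$. Now compare (4.2) and (4.3). ∎

**Corollary 4.4.** *If the triple is Levi-movable, then $\Gamma=\phi\circ\psi^{-1}$ is a rational self-map of $(\mathbb C^\times)^N$ of degree $c$, defined over $\mathbb Q$, with $\Gamma^*(d\log t)=\pm\kappa\,d\log p$.*

## 5. Tropicalizations of volume-preserving maps

In this section, $\Gamma\colon p\mapsto t$ is any rational self-map of $(\mathbb C^\times)^N$ with $\Gamma^*(d\log t)=\pm\kappa\,d\log p$ for a constant $\kappa>0$. We compute its degree. The underlying principle, that a logarithmic volume form determines the monomial valuations, is familiar from log Calabi–Yau geometry (see [GHK]).

For $\mathbf a\in\mathbb R^N$, let $\nu_{\mathbf a}$ be the monomial valuation on $\mathbb C(p)$ given by
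$$\nu_{\mathbf a}\Big(\sum_{\mathbf m}\gamma_{\mathbf m}p^{\mathbf m}\Big):=\min\{\langle\mathbf a,\mathbf m\rangle\mid\gamma_{\mathbf m}\neq0\}.$$
Define $\nu_{\mathbf b}$ on $\mathbb C(t)$ in the same way. We regard $\mathbb C(t)$ as a subfield of $\mathbb C(p)$ through $\Gamma$. The *tropicalization* of $\Gamma$ is the continuous piecewise-linear map
$$\Theta(\mathbf a):=(\nu_{\mathbf a}(t_1),\dots,\nu_{\mathbf a}(t_N)).$$
Call a vector *generic* if its entries are linearly independent over $\mathbb Q$.

We use two facts on valued fields (see [EP]). The extensions of a valuation to a finite Galois extension are conjugate. In residue characteristic zero, the degree of a finite extension is the sum, over all extended valuations, of the ramification index times the residue degree.

**Proposition 5.1.**

1. *Each linear piece of $\Theta$ is an integer matrix of determinant $\pm\kappa$. In particular, $\kappa$ is an integer and $\Theta^{-1}(\kappa\mathbb Z^N)\subseteq\mathbb Z^N$.*
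2. *For every $\mathbf a$, the restriction of $\nu_{\mathbf a}$ to $\mathbb C(t)$ is $\nu_{\Theta(\mathbf a)}$.*
3. *For generic $\mathbf b$, every extension of $\nu_{\mathbf b}$ to $\mathbb C(p)$ is monomial, and $\deg\Gamma=\kappa\cdot\#\Theta^{-1}(\mathbf b)$.*

*Proof.* Let $\mathbf a$ be generic. Each $t_k$ has a unique leading monomial in $p$, and the exponents form the matrix of $\Theta$ near $\mathbf a$. This is also the matrix of constant terms of $(\partial\log t_k/\partial\log p_j)$, whose entries have nonnegative valuation. So its determinant is $\pm\kappa$, which proves (1).

It follows that $\Theta(\mathbf a)$ is generic. A valuation which is trivial on $\mathbb C$ and takes linearly independent values on the coordinates is monomial. This proves (2) for generic $\mathbf a$. The general case follows by continuity of both sides on each fixed element of $\mathbb C(t)$.

Let $\mathbf b$ be generic, and order $\mathbb Q^N$ by $\langle\mathbf b,\cdot\rangle$. The field of Hahn series in $t$ with exponents in $\mathbb Q^N$ is algebraically closed. Hence every extension $\nu$ of $\nu_{\mathbf b}$ is induced by an embedding of $\mathbb C(p)$ into this field. The derivations $t_k\,\partial/\partial t_k$ act termwise on Hahn series.

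Let $\mathbf m_j\in\mathbb Q^N$ be the leading exponent of $p_j$. Taking constant terms as above gives $\det(\mathbf m_1,\dots,\mathbf m_N)=\pm1/\kappa$. So the values $\nu(p_j)$ are linearly independent, and $\nu=\nu_{\mathbf a}$ for some $\mathbf a\in\Theta^{-1}(\mathbf b)$. Its value group corresponds to $\sum_j\mathbb Z\mathbf m_j$, which contains $\mathbb Z^N$ with index $\kappa$. Its residue field is $\mathbb C$. Conversely, each $\mathbf a\in\Theta^{-1}(\mathbf b)$ gives an extension by (2). Summing over the extensions proves (3). ∎

**Example 5.2.** The map
$$t_1=\frac{p_1+p_2p_1^{-1}}{1+p_2},\qquad t_2=\frac{p_2(p_1-p_1^{-1})^2}{(1+p_2)^2}$$
has $\kappa=1$ and degree $2$. Its tropicalization is
$$\Theta(a_1,a_2)=\big(\min(a_1,a_2-a_1)-\min(0,a_2),\ |a_2|-2|a_1|\big).$$
The fiber over $(1,2)$ consists of $(1,4)$ and $(-1,-4)$.

## 6. Transversality and the polyhedral rule

In this section we prove Theorems 2 and 3, and the triple is assumed to be Levi-movable. We show that a failure of transversality produces a nonconstant polynomial curve through the third flag, all of whose points are opposite to both $B$ and $w_0B$. We first rule out such curves when $t\in\mathcal D$.

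Recall that $|\langle\mu,\alpha^\vee\rangle|\leq6$ for every weight $\mu$ of a fundamental module and every root $\alpha$.

**Lemma 6.1.** *In the notation of Proposition 3.2,*
$$\Delta_{\pi_k\varpi_i}(g)\,A_{k,i}(n)=1+Q_{k,i}(q),$$
*where $Q_{k,i}$ is a polynomial without constant term. The absolute values of its coefficients sum to at most $2^{9N}$.*

*Proof.* Put $\lambda:=\varpi_i$. The polynomial $L(t):=\Delta_{\pi_k\lambda}(y_{\mathbf i}(t))$ is homogeneous. By Proposition 3.2 (1), setting $t_{k+1}=\dots=t_N=0$ leaves the single monomial $h_k^\lambda=t^{\mathbf m^0}$. Here $m_l^0=\langle\pi_l^{-1}\pi_k\lambda,\alpha_{i_l}^\vee\rangle$ for $l\leq k$.

Since $t^{\mathbf m}=\prod_jq_j^{m_j+\dots+m_N}$, the first assertion follows if every exponent $\mathbf m$ of $L$ satisfies
$$m_{j+1}+\dots+m_N\geq m_{j+1}^0+\dots+m_N^0\quad\text{for all }j.\tag{6.1}$$
This is clear for $j\geq k$, so let $j<k$. By the contravariant form on $V(\lambda)$, the vector $e_{i_j}^{m_j}\cdots e_{i_1}^{m_1}\bar\pi_kv_\lambda$ is nonzero. Its weight is $\lambda-\sum_{l>j}m_l\alpha_{i_l}$.

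Let $V^\tau$ be the opposite Demazure module generated by $\bar\tau v_\lambda$. If $s_r\tau<\tau$, then $V^{s_r\tau}$ contains $V^\tau$ and is stable under $e_r$. Hence our vector lies in $V^{\pi_j^{-1}\pi_k}$. Its weight is therefore at most $\pi_j^{-1}\pi_k\lambda=\lambda-\sum_{l>j}m_l^0\alpha_{i_l}$. Comparing heights gives (6.1).

Finally, $L$ has at most $7^N$ terms. For $|z|=1$, the operator $y_r(z)$ has norm at most $2^6$ on $V(\lambda)$ in the standard unitary structure. So each coefficient of $L$ has absolute value at most $2^{6N}$ by Cauchy's inequality. ∎

**Lemma 6.2.** *Let $g\colon\mathbb C\to U^-$ and $n\colon\mathbb C\to U$ be polynomial maps with $g(s)B=n(s)w_0B$. Assume that their matrix coefficients in the fundamental modules have degree at most $d:=6N^3$. If $g(0)\in y_{\mathbf i}(\mathcal D)$, then $g$ is constant.*

*Proof.* The functions $A_{k,i}(s):=A_{k,i}(n(s))$ are polynomials of degree at most $d$ which do not vanish at $0$. Near $s=0$, we have $g(s)=y_{\mathbf i}(t(s))$. By Proposition 3.2 (2), each $q_k(s)$ is a product of at most ten factors $A_{l,i}(s)^{\pm1}$. Thus it suffices to show that no $A_{k,i}(s)$ has a zero.

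Suppose otherwise, and let $r$ be the least absolute value of a zero. For $|s|\leq r/2$, we have $2^{-d}\leq|A_{k,i}(s)/A_{k,i}(0)|\leq2^d$, and hence $|q_k(s)|<2^{10d-81N^3}<1$. The identity of Lemma 6.1 holds between rational functions of $s$. So the polynomial
$$\Delta_{\pi_k\varpi_i}(g(s))\,A_{k,i}(s)-1$$
has absolute value less than $2^{9N+10d-81N^3}$ on this disc. Its degree is at most $2d$. By the maximum principle for the reversed polynomial, its absolute value on $|s|=r$ is less than $2^{9N+12d-81N^3}\leq1$. But for some $(k,i)$ it equals $-1$ at a point of this circle, a contradiction. ∎

**Lemma 6.3.** *Let $E_1,E_2,E_3$ be any flags, and $F\in\bigcap_aX_{w_a}(E_a)$. If some $\sigma_j$ is not bijective, then there are polynomial maps $g_a\colon\mathbb C\to\exp\mathfrak m_a$, not all constant, such that*
$$g_a(0)=1,\qquad g_1(s)g_2(s)g_3(s)=1.$$
*The matrix coefficients of $g_a^{\pm1}$ in the fundamental modules have degree at most $6N^3$.*

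*Proof.* Take the largest $j$ for which $\sigma_j$ is not bijective. By (2.2) and Lemma 2.1, we have $\dim\mathfrak m_a^{j+1}=m_a^{j+1}$ for each $a$, and the source of $\sigma_j$ has dimension at least that of its target. So there are $\xi_a\in\mathfrak m_a^j$, not all in $\mathfrak n_F^{j+1}$, with $\xi_1+\xi_2+\xi_3\in\mathfrak n_F^{j+1}$.

If $j=0$, we choose them more carefully. In this case $\mathfrak m_1/\mathfrak m_1^1$ has dimension at least $m_1^0-m_1^1=\dim\mathfrak n/\mathfrak n^1$, so it maps bijectively onto $\mathfrak n_F/\mathfrak n_F^1$. Hence we can take one of $\xi_2,\xi_3$ to be zero. We may assume that $\xi_3=0$, since a relation $g_1g_3g_2=1$ is equivalent to $g_1^{-1}g_2^{-1}g_3^{-1}=1$.

Let $\mathfrak L$ be the Lie algebra of polynomials $\sum_{m\geq1}\zeta_ms^m$ with $\zeta_m\in\mathfrak n_F^{\lceil m/N\rceil}$. Heights and levels of roots are at most $N$, so the elements of $\mathfrak L$ have degree at most $N^2$. Start with $g_a:=\exp(s\xi_a)$. By the Campbell–Hausdorff formula, the following holds for $i=j+1$:
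$$g_1g_2\in\exp\mathfrak L,\qquad g_3\in\exp\mathfrak L,\qquad\zeta:=\log(g_1g_2g_3)\in\mathfrak n_F^i[s].\tag{6.2}$$

Assume (6.2) for some $i>j$. Modulo $\mathfrak n_F^{i+1}$, the polynomial $\zeta$ has degree at most $Ni$. Since $\sigma_i$ is bijective, there are $\eta_a\in s\,\mathfrak m_a^i[s]$ of degree at most $Ni$ with $\sum_a\eta_a\equiv-\zeta$ modulo $\mathfrak n_F^{i+1}$. They belong to $\mathfrak L$. Replace $(g_1,g_2,g_3)$ by
$$(e^{\eta_1}g_1,\ g_2e^{\eta_2},\ g_3e^{\eta_3}).$$
As $[\mathfrak n_F^1,\mathfrak n_F^i]\subseteq\mathfrak n_F^{i+1}$, we obtain (6.2) for $i+1$. After finitely many steps, $g_1g_2g_3=1$. The $g_a$ are unchanged modulo $\exp\mathfrak n_F^{j+1}$, so they are not all constant.

Each $g_a^{\pm1}$ is a product of exponentials of $\mathfrak n_F$-valued polynomials of degree at most $N^2$. Since $\langle\varpi_i,2\rho^\vee\rangle\leq6N$, a product of more than $6N$ elements of $\mathfrak n_F$ annihilates every fundamental module. This gives the degree bound. ∎

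**Theorem 6.4.** *For $t\in\mathcal D$, the intersection $X_w\cap X^u\cap y_{\mathbf i}(t)X_{w_0v}$ lies in the three open cells and is transverse. The map $\phi$ is a covering of degree $c$ over $y_{\mathbf i}(\mathcal D)$.*

*Proof.* The intersection is $\bigcap_aX_{w_a}(E_a)$ for $E_1=B$, $E_2=w_0B$, and $E_3=gB=nw_0B$, where $g=y_{\mathbf i}(t)$. Let $F$ be one of its points, and suppose that some $\sigma_j$ is not bijective.

Take $g_a(s)$ as in Lemma 6.3. Then $g_1(s)\in U$, $g_2(s)\in U^-$, and $g_3(s)$ fixes $E_3$. Hence
$$g_2(s)\,gB=g_1(s)^{-1}nw_0B.$$
By Lemma 6.2, $g_2=1$. Since $U$ acts freely on $C_{w_0}$, we get $g_1=1$, and then $g_3=1$. This is a contradiction.

So all $\sigma_j$, and hence $\sigma$, are bijective. In particular, equality holds in (2.2). Thus $F$ lies in the open cells, and they are transverse at $F$. The family of these intersections is proper and locally biholomorphic over $\mathcal D$, so it is a covering. ∎

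We can now prove the rule.

**Theorem 6.5.** *Let $0<b_1<\dots<b_N$ be real numbers. Then $c=\kappa\cdot\#\Theta^{-1}(\mathbf b)$. If the $b_k$ are integers, then*
$$c_{u,v}^w=\kappa\cdot\#\{\mathbf a\in\mathbb Z^N\mid\Theta(\mathbf a)=\kappa\mathbf b\}.$$
*If $\kappa=1$, then the covering in Theorem 6.4 is trivial, its sheets correspond bijectively to $\Theta^{-1}(\mathbf b)$, and its fibers over real $t\in\mathcal D$ consist of real points.*

*Proof.* In the coordinates $q$, the set $\mathcal D$ is a product of punctured discs. So the covering becomes trivial after adjoining $q_1^{1/m},\dots,q_N^{1/m}$ for some $m$. On each sheet, a regular function on $Z$ becomes a holomorphic algebraic function. After multiplication by a polynomial it is bounded near the origin, so it extends meromorphically. The sheets therefore give all $c$ embeddings over $\mathbb C(t)$
$$\iota\colon\mathbb C(p)\hookrightarrow\mathcal K:=\mathrm{Frac}\,\mathbb C[[q_1^{1/m},\dots,q_N^{1/m}]].$$

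Their images generate a Galois extension $\mathcal L$ of $\mathbb C(t)$. Multiplying the $q_k^{1/m}$ by $m$-th roots of unity defines automorphisms of $\mathcal K$. They restrict to a subgroup $\mathcal G\subseteq\mathrm{Gal}(\mathcal L/\mathbb C(t))$ with fixed field $\mathcal L\cap\mathrm{Frac}\,\mathbb C[[q]]$.

The assumption on $\mathbf b$ says that $\nu_{\mathbf b}(q_k)>0$ for all $k$. So $\nu_{\mathbf b}$ extends to $\mathcal K$ by taking the least weight of a term, and its value on a fixed element is continuous in $\mathbf b$.

We claim that the decomposition group of $\nu_{\mathbf b}|_{\mathcal L}$ is $\mathcal G$. Clearly $\mathcal G$ preserves this valuation. Conversely, an automorphism preserving it is continuous, so it fixes the closure of $\mathbb C(t)$ in $\mathcal L$. This closure contains $\mathcal L\cap\mathrm{Frac}\,\mathbb C[[q]]$, and hence the automorphism lies in $\mathcal G$.

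Thus the extensions of $\nu_{\mathbf b}$ to $\mathbb C(p)$ are the valuations $\nu_{\mathbf b}\circ\iota$, and they correspond bijectively to the $\mathcal G$-orbits of embeddings. In particular, their number does not depend on $\mathbf b$. By Proposition 5.1 (3), this number is $c/\kappa$, and the extensions are monomial for generic $\mathbf b$. By continuity, they are monomial for all $\mathbf b$ under consideration. Proposition 5.1 (2) now identifies them with $\Theta^{-1}(\mathbf b)$. This proves the first assertion, and the second follows from Proposition 5.1 (1).

If $\kappa=1$, then every orbit is a singleton. So the covering is trivial, and a sheet $\iota$ is determined by the vector $(\nu_{\mathbf b}(\iota p_j))_j$. If $t\mapsto F(t)$ is a sheet, then so is $t\mapsto\overline{F(\bar t)}$. The expansions of $p_j$ on these two sheets have conjugate coefficients, and hence the same valuation. The two sheets therefore coincide, so $F(t)$ is real for real $t$. ∎

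**Example 6.6.** For the Lagrangian Grassmannian of $Sp_4$, and for the adjoint variety of $G_2$, let $u=v$ and $w$ be the elements of $W^P$ of lengths $1$ and $2$. In both cases $\Phi(u)$ consists of a long root, and $\Phi(w)$ of a long and a short root, all of level $1$. So $\kappa=2$ and $\kappa=3$, respectively. These are the values of $c_{u,v}^w$ given by Chevalley's formula, and the fiber of $\Theta$ is a single point.

## 7. Counting complexity in types $A$, $B$, $C$, $D$

A function is in $\#\mathrm P$ if it counts strings of polynomial length which can be recognized in polynomial time. In this section we deduce Corollary 4 from Theorem 6.4. The strings will be canonical roundings of the intersection points. We do not claim that $\Theta$ itself can be evaluated in polynomial time.

**Theorem 7.1.** *Take as input a classical type, a rank, a parabolic subgroup $P$, and elements $u,v,w\in W^P$ written as (signed) permutations. The coefficient of $[X^w]$ in $[X^u]\odot[X^v]$ is in $\#\mathrm P$.*

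*Proof.* We first check the conditions on $\ell(w)-\ell(u)-\ell(v)$ and $\chi_w-\chi_u-\chi_v$, and reject all strings if they fail. We work with matrices in the vector representation. A quantity is called *moderate* if it is bounded by $2^{(2N)^C}$ for an absolute constant $C$. Fix $t\in\mathcal D$ by $q_k=2^{-81N^3-1}$, and put
$$E_1=B,\qquad E_2=w_0B,\qquad E_3=y_{\mathbf i}(t)B=nw_0B.$$

Let $\beta_1,\beta_2,\beta_3$ be the maps of Sect. 3 for reduced words of $w_1,w_2^{-1},w_3^{-1}$. Define
$$\Psi\colon\mathbb C^{2N}\to(G/B)^2,\qquad z=(z^1,z^2,z^3)\mapsto\big(\beta_1(z^1)\beta_2(z^2)B,\ \beta_1(z^1)\beta_3(z^3)B\big).$$
Through $F=\beta_1(z^1)B$, the fibers of $\Psi$ are the intersections of the three open cells, and $\Psi$ is étale exactly at their transverse points.

Choose one matrix entry for each positive root as coordinates on $U\cong C_{w_0}$. By Gaussian elimination, $\Psi=(P_1/P_0,\dots,P_{2N}/P_0)$, where $P_0$ is a product of minors which is nonzero exactly on $\Psi^{-1}(C_{w_0}^2)$. After clearing numerical denominators, the $P_i$ have moderate integer coefficients and polynomially bounded degree. They and their derivatives can be evaluated in polynomial time. If $(\theta_i)$ are the coordinates of $(E_2,E_3)$, then the fiber is the zero set of the square system
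$$\mathbf P:=(P_1-\theta_1P_0,\ \dots,\ P_{2N}-\theta_{2N}P_0,\ z_0P_0-1),$$
with one additional variable $z_0$. In Steps 1–3 we assume that $c\neq0$.

*Step 1: there is a moderate $M_0$ such that, for $\gamma_a\in G$ with $\|\gamma_a-1\|\leq1/M_0$, the intersection $\bigcap_aX_{w_a}(\gamma_aE_a)$ lies in the open cells and is transverse.*

The matrix $n$ is moderate, since it is obtained by Gaussian elimination with pivots which are monomials in $t$. Gaussian elimination on matrices close to the identity moves the perturbed triple to $(B,w_0B,n'w_0B)$, with $\|n'-n\|$ at most a moderate multiple of $1/M_0$. The numbers $A_{k,i}(n)^{\pm1}$ are moderate, as are the Lipschitz constants of the $A_{k,i}$ near $n$. By Proposition 3.2, a sufficiently large moderate $M_0$ ensures that $n'w_0B=y_{\mathbf i}(t')B$ with $t'\in\mathcal D$. Now apply Theorem 6.4.

*Step 2: the zeros of $\mathbf P$ are moderate.*

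For a reduced word $\mathbf j$ of $\tau$, write $\beta_{\leq m}B=k_1\cdots k_mB$ for all $m$, where $k_m$ lies in the copy of $SU(2)$ indexed by $j_m$. Let $\delta_m$ be the lower left entry of $k_m$. Replacing $k_m$ by a nearest diagonal element of $SU(2)$ moves $\beta_{\mathbf j}B$ into $X_\tau\setminus C_\tau$, by an element within $O(|\delta_m|)$ of the identity. For $\beta_1$, Step 1 therefore shows that all $1/\delta_m$ are moderate.

By (3.2), $k_1\cdots k_m\in\beta_{\leq m}h_mU$ with $h_m=s_{j_m}(h_{m-1})\alpha_{j_m}^\vee(\delta_m)$, so $h_m^{\pm1}$ is moderate. Put $\bar\pi:=\bar s_{j_1}\cdots\bar s_{j_m}$. Then $\bar\pi^{-1}\beta_{\leq m}$ is the lower triangular factor of $\bar\pi^{-1}k_1\cdots k_m$, with pivots given by $h_m$. So all $\beta_{\leq m}$ are moderate, and hence so is $z^1$.

The same argument applies to $z^2$ and $z^3$, after conjugating the perturbation by the moderate matrix $\beta_1$. Finally, $\bar w_0^{-1}\beta_1\beta_2$ and $\bar w_0^{-1}n^{-1}\beta_1\beta_3$ are moderate elements of $B$ with moderate inverses. So $z_0=1/P_0$ is moderate.

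*Step 3: at each zero, $(\mathbf P')^{-1}$ is moderate.*

Write $\det\Psi'=J/P_0^{4N}$, where $J$ is a nonzero integer polynomial of polynomially bounded degree $e$. By Steps 1 and 2, $J$ does not vanish within a distance $r$ of a point $z$ of the fiber, where $1/r$ is moderate. There is a point $z'$ with all $|z_i'|=1$ and $|J(z')|\geq1$. Factoring $J$ on the line through $z$ and $z'$ gives
$$1\leq|J(z)|\,(1+\|z'-z\|/r)^e.$$
So $1/J(z)$ is moderate. As $\det\mathbf P'=\pm P_0^{2N+1}\det\Psi'$ at a zero, the claim follows from Cramer's rule.

*Step 4: one string for each zero.*

Regard the variables as $m:=4N+2$ real coordinates, with the maximum norm. We use the Newton–Kantorovich theorem in the following form, for $M\geq1$. Suppose that $\mathbf P'$ is $M$-Lipschitz on the unit ball about $z$, that $\|\mathbf P'(z)^{-1}\|\leq M$, and that $\|\mathbf P(z)\|\leq M^{-3}/4$. Then Newton's iteration from $z$ converges quadratically to a nondegenerate zero, which is the only zero within distance $M^{-2}$ of $z$.

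By Steps 2 and 3, we can choose a ball of moderate radius and moderate integers $M$ and $1/\delta$, all depending only on $N$, with two properties. The Lipschitz condition holds at every point of the ball. When $c\neq0$, every point within $2\delta$ of a zero lies in the ball, satisfies the other two inequalities, and converges to that zero.

Put $\delta':=\delta/(10(m+1))$. For a rational point $z$ of the ball satisfying the two inequalities, let $\mathcal N(z)$ be a $\delta'$-approximation of the limit, computed by a fixed polynomial-time procedure. For $0\leq j\leq m$, consider the grid
$$\Lambda_j:=\delta\,\mathbb Z^m+10j\delta'\,(1,\dots,1).$$
Call $z\in\Lambda_j$ *good* if $\mathcal N(z)$ is defined and $\|\mathcal N(z)-z\|\leq\delta/2-3\delta'$.

Suppose that $c\neq0$, and let $\zeta$ be a zero. Each coordinate of $\zeta$ is within $4\delta'$ of a wall of the cubes of side $\delta$ centered on $\Lambda_j$ for at most one $j$. So for some $j$ no coordinate is, and then the point of $\Lambda_j$ nearest to $\zeta$ is good.

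Moreover, a good point of $\Lambda_j$ with limit $\zeta$ is the unique point of $\Lambda_j$ nearest to any $\delta'$-approximation of $\zeta$. Thus, from one good point, we can list in polynomial time all good points with the same limit. Accept $(j,z)$ if $z\in\Lambda_j$ is good and no good point with the same limit has a smaller index. Exactly one pair is accepted for each of the $c$ zeros.

If $c=0$, then $\mathbf P$ has no nondegenerate zero, since such a zero would persist for general flags. In this case nothing is accepted. ∎
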